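\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\poly}{\operatorname{poly}}
\numberwithin{equation}{section}

\title{\textbf{Matching the Exponential Mechanism with a\\ Non-Private Oracle via Input Smoothing}}
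\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study private selection from an exponentially large family $\cF\subseteq\{0,1\}^N$, for an arbitrary score of sensitivity one. The algorithm sees the score only through a non-private oracle that maximizes it after a linear function has been added. We give a pure $\eps$-differentially private algorithm that makes polynomially many oracle calls and, with probability at least $1-\beta$, returns a candidate within
\[
 O\!\left(\frac{\log|\cF|}{\eps}\cdot\log^4(2N)\log(1/\beta)\right)
\]
of the best score. The first factor is the error of the exponential mechanism and is necessary.

This closes, up to logarithms, the gap between the exponential mechanism and the oracle-efficient bound $N^2/\eps$ of Neel, Roth and Wu (2019). It follows that every polynomial-time solvable $0/1$ linear optimization problem has a polynomial-time private algorithm with nearly the error of the exponential mechanism. We also obtain near-optimal private isotonic regression on every poset in polynomial time, answering a question of Ghazi, Kamath, Kumar and Manurangsi (2022). As in Zou's recent approach to query release, we smooth the input and control second derivatives, and never sample from or count the output space.
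\end{abstract}

\section{Introduction}

Much of data analysis consists of choosing the best of many candidates: a classifier, an assignment, a network. Formally, there is a public family $\cF\subseteq\{0,1\}^N$, and a database $D$ gives each candidate a score $f_D(v)\in\R$. The chosen candidate may reveal the records that made it the best, so we ask for differential privacy.

\begin{definition}[Pure differential privacy \cite{DMNS06}]
Two databases are \emph{neighbors} if they differ in one record. An algorithm $\mathcal M$ is \emph{$\eps$-DP} if $\Pr[\mathcal M(D)\in S]\le e^\eps\Pr[\mathcal M(D')\in S]$ for all neighbors $D,D'$ and all events $S$.
\end{definition}

We assume only that the score has \emph{sensitivity one}: $|f_D(v)-f_{D'}(v)|\le1$ for all $v$ and all neighbors. The error of an output $\widehat v\in\cF$ is $\max_v f_D(v)-f_D(\widehat v)$.

The exponential mechanism of McSherry and Talwar \cite{MT07} determines the optimal error. It draws $v$ with probability proportional to $e^{\eps f_D(v)/2}$ and has error $O(\log|\cF|/\eps)$. A packing argument \cite{HT10} shows that this order is necessary, already when $f_D(v)$ counts the records equal to $v$. The mechanism underlies the general results on private learning \cite{KLNRS11} and private synthetic data \cite{BLR13}.

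Its weakness is the running time. Gupta, Ligett, McSherry, Roth and Talwar \cite{GLMRT10} therefore designed efficient substitutes problem by problem, and Huang and Kannan \cite{HK12} implemented the mechanism in cases where approximate counting is tractable. But counting can be much harder than optimizing. A maximum-weight up-set of a poset is found by one minimum cut \cite{Pic76}, while approximately counting up-sets is as hard as approximately counting independent sets in bipartite graphs \cite{DGGJ04}. For linear scores one can instead sample from the convex hull of $\cF$, as in \cite{BST14}, and decompose the sample into vertices. The error is then the dimension $N/\eps$, which may be exponentially larger than $\log|\cF|/\eps$.

Neel, Roth and Wu \cite{NRW19} asked how far private optimization can be reduced to non-private optimization. In our notation, their algorithm uses the following oracle.

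\begin{definition}[Optimization oracle]\label{def:oracle}
Given $c\ge0$ and $\theta\in\R^N$, the oracle returns a maximizer $v\in\cF$ of $c f_D(v)+\ip{\theta}{v}$, together with $f_D(v)$. Ties may be broken arbitrarily.
\end{definition}

For linear scores this is the non-private problem itself. For learning it is weighted empirical risk minimization, with hypotheses encoded by their labels on $N$ public points. Neel, Roth and Wu obtain pure privacy with error of order $N^2/\eps$, and they state a bound of order $N^{3/2}$ for approximate privacy. Later work treats Lipschitz objectives on discrete domains \cite{NRVW20} and learning with public data, where the classification bound is quadratic in the VC dimension \cite{BBDSW24}. These results lose polynomial factors against the exponential mechanism. The same obstacle appears in private isotonic regression. There the near-optimal algorithm of Ghazi, Kamath, Kumar and Manurangsi \cite{GKKM22} takes time exponential in the width of the poset, and they ask whether this can be improved.

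Very recently, Zou \cite{Zou26} removed a similar obstacle in query release. The optimal construction of Fitzsimons \cite{Fit26} normalizes over an exponentially large output space. Zou instead perturbs the \emph{input}, and uses a lower bound on the second derivative of a log-likelihood to control its first derivative.

\textbf{Our Contribution.} For private optimization, we show that the oracle of Definition~\ref{def:oracle} suffices to match the exponential mechanism up to logarithmic factors. We smooth the objective by a random linear term, which bounds the average curvature of its optimal value. We then locate the smoothed maximizer by sampling from densities of bounded log-curvature, whose slopes act as small further perturbations of the input.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following holds. Let $\cF\subseteq\{0,1\}^N$ with $|\cF|\ge2$, let $f$ have sensitivity one, and let $0<\eps\le1$ and $0<\beta<1/2$. There is an $\eps$-DP algorithm whose output $\widehat v\in\cF$ satisfies, for every database $D$,
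\[
 \Pr\!\left[f_D(\widehat v)<\max_{v\in\cF}f_D(v)-\frac{C\log|\cF|\,\log^4(2N)\log(1/\beta)}{\eps}\right]\le\beta .
\]
It accesses $\cF$ and $D$ only through the oracle. The number of oracle calls and of other operations is $\poly(N,\log(1/\eps),\log(1/\beta))$.
\end{theorem}

The score need not be linear, Lipschitz or bounded, and the algorithm need not know $|\cF|$. Table~\ref{tab} compares the known bounds. We record three consequences, in all of which $\eps$ and $\beta$ are as above.

\begin{corollary}[Combinatorial optimization]\label{cor:comb}
Suppose linear functions can be maximized over $\cF$ in polynomial time. Let each record be a vector $a_i\in\R^N$ with $0\le\ip{a_i}{v}\le1$ on $\cF$. Then $\sum_i\ip{a_i}{v}$ can be maximized under $\eps$-DP in polynomial time with the error of Theorem~\ref{thm:main}.
\end{corollary}

For common bases of two matroids of rank $r$ on $N$ elements, for example, the error is $r\operatorname{polylog}(N)/\eps$ at constant $\beta$.

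A \emph{separator set} for a class $\cQ$ of $\{0,1\}$-valued functions is a set of points on which any two members of $\cQ$ differ somewhere.

\begin{corollary}[Empirical risk minimization]\label{cor:erm}
Let $\cQ$ have a separator set of size $N$, and suppose an oracle minimizes $\sum_i w_iq(a_i)$ over $q\in\cQ$ for real weights $w_i$. An oracle-efficient $\eps$-DP algorithm, given $n$ records $a_i$, minimizes $\frac1n\sum_iq(a_i)$ over $\cQ$ to within $O(\log|\cQ|\log^4(2N)\log(1/\beta)/(\eps n))$ with probability at least $1-\beta$.
\end{corollary}

This is the setting of \cite{NRW19}, where the bound is of order $N^2/(\eps n)$. Note that $\log|\cQ|\le N$.

\begin{corollary}[Isotonic regression]\label{cor:iso}
Let $X$ be a public poset with $N$ elements and width $w$. Let $\phi(\cdot,b)$ be an efficiently computable $1$-Lipschitz loss on $[0,1]$ for each label $b$. There is an $\eps$-DP algorithm that, given $n$ records $(a_i,b_i)$ with $a_i\in X$, runs in time $\poly(N,n,\log(1/\eps),\log(1/\beta))$ and outputs a monotone $h:X\to[0,1]$. With probability at least $1-\beta$, the loss $\frac1n\sum_i\phi(h(a_i),b_i)$ exceeds the minimum over monotone functions by
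\[
 O\!\left(\frac{w\log^5(2N)\log^2(2n)\log(2n/\beta)}{\eps n}\right).
\]
\end{corollary}

Up to logarithms, this matches both the inefficient upper bound and the lower bound of \cite{GKKM22}.

\paragraph{What remains open.}
We do not know whether the logarithmic factors are needed. The oracle must be exact, for privacy as well as accuracy. Our running time is polynomial in the encoding length $N$, so we do not decide the broader question of \cite{NRW19} about classes that have no small separator set.

\begin{table}[h]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Method & Error times $\eps$ & Privacy & Cost\\
\midrule
Exponential mechanism \cite{MT07} & $\log|\cF|$ & pure & time $|\cF|$\\
Laplace perturbation \cite{NRW19} & $N^2$ & pure & one call\\
Gaussian perturbation, as stated in \cite{NRW19} & $N^{3/2}\sqrt{\log(1/\delta)}$ & approximate & one call\\
Convex hull sampling (linear scores only) & $N$ & pure & $\poly(N)$ calls\\
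This paper & $\log|\cF|\log^4(2N)$ & pure & $\poly(N)$ calls\\
\bottomrule
\end{tabular}
\caption{Private selection from $\cF\subseteq\{0,1\}^N$ at constant failure probability. The bounds of \cite{NRW19} are for sums of Boolean queries.}\label{tab}
\end{table}

\section{Technical Overview}

Write $K=\operatorname{conv}\cF$ and $\ell=\max\{1,\log|\cF|\}$, and let $g$ be a standard Gaussian vector. For an objective $G:\cF\to\R$, let $u$ be its maximizer and $\bar G$ its concave envelope on $K$.

\subsection{The First-Order Barrier}

The analysis in \cite{NRW19} absorbs the change of one record by shifting all $N$ coordinates of the noise. This forces noise of scale $N/\eps$ in each coordinate and error $N^2/\eps$. Working on $K$ makes the problem convex, but $K$ has dimension $N$ even when $\cF$ is small. We need convexity for efficiency and the count $\ell$ for accuracy.

\subsection{Sampling on the Input Side}

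We release a point $y\in\R^N$ that tells the next oracle calls where to look. Its density is proportional to $e^{F(y)}$, where
\begin{equation}\label{eq:F}
 F(y)=F_{G,a,\lambda}(y)=\max_{x\in K}\Big\{\bar G(x)-\frac\lambda4\norm{x-a}^2-\frac\lambda2\norm{x-y}^2\Big\}
\end{equation}
and $a$ is the point released before. The draw is private because $F$ has the same sensitivity as $G$. It is tractable because $F$ is concave and can be evaluated with the oracle.

The key property is the curvature bound $\nabla^2F\succeq-\lambda I$. As in \cite{Zou26}, it says that a steep slope must persist:
\[
 e^{F(y+b)}\ge e^{F(y)}\exp\big(\ip{\nabla F(y)}{b}-\lambda\norm b^2/2\big).
\]
Integrating in $y$ gives $\E e^{\ip{\nabla F}{b}}\le e^{\lambda\norm b^2/2}$, so steep slopes are rare. Moreover $y=x+\theta/\lambda$, where $\theta=-\nabla F(y)$ and $x$ maximizes the first two terms of \eqref{eq:F} plus $\ip\theta x$. Thus the draw behaves like one optimization whose input has been perturbed by noise no larger than $\sqrt\lambda\,g$.

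\subsection{Intuition: Distant Rivals Imply Rising Averages}

Such a perturbation could still move the maximizer far. Let $W(s)$ be the expected increase of the optimal value when $\sqrt s\ip gv$ is added to $G$. The ratio $W(s)/s$ is an averaged second difference of the optimal value. A nearly optimal point far from $u$ would overtake $u$ for about half of the perturbations and make $W(s)$ large. So a bound $W(s)\le rs$ excludes distant rivals, and we show that one draw then increases the squared distance from $x$ to $u$ by only $O(r)$.

We obtain this bound by smoothing the input. The expected optimal value is convex in the noise level. Hence, after one Gaussian perturbation of variance $t$, a further perturbation of small variance $s$ adds only about an $s/t$ fraction of the total increase.

\subsection{The Full Algorithm}

We fix one smoothing perturbation and make $J=O(\log N)$ draws, doubling $\lambda$ each time until it reaches a target $\mu$. This yields a noisy copy $z$ of the smoothed maximizer. We then add $-\frac\mu2\norm{v-z}^2$ to the objective. On $\{0,1\}^N$ this penalty is affine, so the oracle can handle it, and its effect is governed by a maximum over $|\cF|$ points. This is where $\ell$ replaces $N$. The penalty concentrates the objective near $z$, so the next smoothing step gives about half the previous value of $r$. After $O(\log N)$ phases the nearest vertex to $z$ is the maximizer.

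\paragraph{Related ideas.}
Input smoothing and the use of log-curvature to control slopes also appear in \cite{Zou26}. Zou's sparse Laplace lemma itself does not apply here, because our curvature bound is in the variable $y$ and not in the database. Doubling a proximal term is the localization method of \cite{FKT20}. Stability of randomly perturbed maximizers goes back to \cite{MVV87,KV05}, and Gaussian versions appear in \cite{Cha14,BBDSW24}. Densities of the form \eqref{eq:F} are related to the Wills functional \cite{Vit96}. The subgaussian bound on slopes is known, see \cite{AC24}, and Lemma~\ref{lem:slope} strengthens it by a standard interpolation, as in \cite{NPV14}. Our last step, mixing in a rare data-independent output, is also standard \cite{BV19,LWMW25}.

\section{Preliminaries}

Norms are Euclidean and logarithms are natural unless a base is shown. Note that $\ell\le N$. The concave envelope is
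\[
 \bar G(x)=\max\Big\{\sum_v p_vG(v):p\text{ a distribution on }\cF,\ \sum_vp_vv=x\Big\}.
\]
It is concave and continuous on $K$. If $|G-G'|\le\eta$ on $\cF$, then $|\bar G-\bar G'|\le\eta$ on $K$. Also $\bar G+\ip\theta\cdot$ has the same maximum on $K$ as $G+\ip\theta\cdot$ has on $\cF$.

\subsection{Basics of Differential Privacy}

We use the following facts \cite{MT07,DR14}. Privacy is preserved by post-processing, and privacy parameters add under adaptive composition. If $|F_D-F_{D'}|\le\eta$ pointwise for neighbors, then a draw with density proportional to $e^{F_D}$ is $2\eta$-DP. A draw from $k$ candidates with weights $e^{\eta f_D}$ has score within $\log(k/\gamma)/\eta$ of the best one with probability at least $1-\gamma$.

\subsection{Probability Tools}

\begin{definition}
A random vector $\theta\in\R^N$ is \emph{$s$-dominated} if $\E H(\theta)\le\E H(\sqrt s\,g)$ for every convex Lipschitz function $H$.
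\end{definition}

Suppose $\theta$ is $s$-dominated and, conditionally on $\theta$, the vector $\theta'$ is $s'$-dominated. Then $\theta+\theta'$ is $(s+s')$-dominated, because $b\mapsto\E H(b+\sqrt{s'}g)$ is convex and Lipschitz.

\begin{lemma}[Offset maximal inequality, cf.\ \cite{LRS15}]\label{lem:offset}
If $\theta$ is $s$-dominated, $u\in\cF$ is fixed and $s,a>0$, then
\[
 \E\max_{v\in\cF}\big\{\ip{\theta}{v-u}-a\norm{v-u}^2\big\}\le\frac{s\ell}{2a}.
\]
\end{lemma}
\begin{proof}
The maximum is convex and Lipschitz in $\theta$, so we may take $\theta=\sqrt s\,g$. Call the $v$-th term $X_v$ and put $b=2a/s$. Then $\E e^{bX_v}=1$, so $\E\max_vX_v\le b^{-1}\log\sum_v\E e^{bX_v}\le\ell/b$.
\end{proof}

\section{Input Smoothing and Curvature}

For $G:\cF\to\R$ with lexicographically first maximizer $u$, define
\[
 \Xi_G(\theta)=\max_{v\in\cF}\{G(v)-G(u)+\ip{\theta}{v-u}\},\qquad W_G(s)=\E\,\Xi_G(\sqrt s\,g).
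\]
The function $\Xi_G$ is nonnegative, convex and Lipschitz, and
\begin{equation}\label{eq:Xi}
 \Xi_G(\theta)\ge\bar G(x)-G(u)+\ip{\theta}{x-u}\qquad\text{for all }x\in K.
\end{equation}

\begin{lemma}[Smoothing bounds the average curvature]\label{lem:smooth}
Let $A:\cF\to\R$ and $\psi(b)=\E\max_v\{A(v)+b\ip gv\}$. Let $G=A+\sqrt t\ip{g'}{\cdot}$, where $t>0$ and $g'$ is standard Gaussian. For $0<s\le3t$,
\[
 \E_{g'}W_G(s)\le\frac{s}{2t}\big(\psi(2\sqrt t)-\psi(0)\big).
\]
\end{lemma}
\begin{proof}
Since $\E\ip gu=0$, the left side equals $\psi(\sqrt{t+s})-\psi(\sqrt t)$. The function $\psi$ is convex and even, so it is nondecreasing on $[0,\infty)$. Its average slope on $[\sqrt t,\sqrt{t+s}]$ is at most its average slope on $[\sqrt t,2\sqrt t]$, which is at most $(\psi(2\sqrt t)-\psi(0))/\sqrt t$. Finally, $\sqrt{t+s}-\sqrt t\le s/(2\sqrt t)$.
\end{proof}

\begin{lemma}[Distant rivals]\label{lem:rival}
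For $x\in K$ and $s>0$,
\[
 \norm{x-u}\le\sqrt{2\pi/s}\,\big(W_G(s)+G(u)-\bar G(x)\big).
\]
\end{lemma}
\begin{proof}
Let $\delta=G(u)-\bar G(x)\ge0$. By \eqref{eq:Xi} and nonnegativity, $\Xi_G(\sqrt s\,g)\ge\sqrt s\,\ip{g}{x-u}_+-\delta$. Take expectations and use $\E\ip{g}{x-u}_+=\norm{x-u}/\sqrt{2\pi}$.
\end{proof}

\begin{lemma}[Curvature controls the slope]\label{lem:slope}
Let $F:\R^N\to\R$ be strongly concave with $F+\frac\lambda2\norm\cdot^2$ convex. If $Y$ has density proportional to $e^F$, then $\theta=-\nabla F(Y)$ is $\lambda$-dominated.
\end{lemma}
\begin{proof}
The hypotheses imply that $\nabla F$ exists and is Lipschitz, that $M=-\nabla^2F$ satisfies $M\preceq\lambda I$ almost everywhere, and that $Y$ has Gaussian tails. Hence integration by parts gives $\E\ip{\theta}{\Phi(Y)}=\E\operatorname{div}\Phi(Y)$ for every bounded Lipschitz vector field $\Phi$.

A convex Lipschitz function is a uniform limit of its Gaussian mollifications. So we may assume that $H$ is convex and smooth, with bounded first and second derivatives. Take $g$ independent of $Y$, and put $Z_t=\sqrt t\,\theta+\sqrt{(1-t)\lambda}\,g$. For $0<t<1$, integrating by parts in $Y$ and in $g$ gives
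\begin{align*}
 \frac{d}{dt}\E H(Z_t)
 &=\frac{1}{2\sqrt t}\E\ip{\theta}{\nabla H(Z_t)}-\frac{\sqrt\lambda}{2\sqrt{1-t}}\E\ip{g}{\nabla H(Z_t)}\\
 &=\frac12\E\operatorname{tr}\big[\nabla^2H(Z_t)\,(M(Y)-\lambda I)\big]\le0,
\end{align*}
because $\nabla^2H\succeq0$. Therefore $\E H(Z_1)\le\E H(Z_0)$.
\end{proof}

\section{A Private Localization Process}

Algorithm~\ref{alg:locate} releases a noisy copy of the maximizer of $G$. For now we assume exact sampling.

\begin{algorithm}[h]
\caption{$\mathsf{Locate}(G,\mu,J)$}\label{alg:locate}
\begin{algorithmic}[1]
\State Set $y_0=0$.
\For{$j=1,\dots,J$}
 \State Set $\lambda_j=2^{j-J}\mu$.
 \State Draw $y_j$ with density proportional to $\exp F_{G,y_{j-1},\lambda_j}$, defined in \eqref{eq:F}.
\EndFor
\State Return $y_J$.
\end{algorithmic}
\end{algorithm}

\subsection{Derivatives of the Sampling Density}

\begin{lemma}\label{lem:F}
Let $F=F_{G,a,\lambda}$, and let $x=x(y)$ be the unique maximizer in \eqref{eq:F}. Then $F$ is $(\lambda/3)$-strongly concave and $F+\frac\lambda2\norm\cdot^2$ is convex. Further, $\theta=-\nabla F(y)$ equals $\lambda(y-x)$, and
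\begin{equation}\label{eq:opt}
 G(u)-\bar G(x)\le\Big\langle\frac\lambda2(x-a)-\theta,\ u-x\Big\rangle .
\end{equation}
\end{lemma}
\begin{proof}
Completing the square gives
\begin{equation}\label{eq:square}
 F(y)=\max_{x\in K}\Big\{\bar G(x)-\frac{3\lambda}4\norm{x-z}^2\Big\}-\frac\lambda6\norm{y-a}^2,\qquad z=\frac{a+2y}3 .
\end{equation}
The first term is a partial maximum of a jointly concave function, so it is concave in $y$. This proves strong concavity. By \eqref{eq:F}, $F(y)+\frac\lambda2\norm y^2$ is a maximum of affine functions of $y$, so it is convex. The maximizer is unique by strict concavity, and Danskin's theorem gives $\nabla F(y)=\lambda(x-y)$. The two quadratic terms in \eqref{eq:F} have gradient $\theta-\frac\lambda2(x-a)$ at $x$. So \eqref{eq:opt} is the first-order optimality condition at $x$ in the direction of $u$.
\end{proof}

The next lemma is proved in Appendix~\ref{app}.

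\begin{lemma}[Sampling with the oracle]\label{lem:sample}
Let $G=\eta f_D+\ip w\cdot+\mathrm{const}$ with $\eta>0$ and $w$ known, and let $0<\xi<1/2$. One can sample within total variation distance $\xi$ of the density proportional to $\exp F_{G,a,\lambda}$. The number of oracle calls and operations is polynomial in $N$, $\lambda$, $1/\lambda$, $\log(1/\xi)$ and $\log(2+\norm a)$. The norm of the sample is at most a polynomial in the first four of these.
\end{lemma}

\subsection{Progress of Localization}

\begin{proposition}\label{prop:locate}
Fix $G$, with maximizer $u$. The output of $\mathsf{Locate}(G,\mu,J)$ can be written as $x+\theta/\mu$, where $\theta$ is $\mu$-dominated and
\[
 \E\norm{x-u}^2\le\sqrt{2\pi N\lambda_1}\left(\frac{W_G(4\lambda_1)}{\lambda_1}+\frac N8\right)+\sum_{j=2}^J\frac{4\,W_G(3\lambda_j/2)}{\lambda_j}.
\]
\end{proposition}
\begin{proof}
Write $y_j=x_j+\theta_j/\lambda_j$ as in Lemma~\ref{lem:F}. By Lemma~\ref{lem:slope}, $\theta_j$ is $\lambda_j$-dominated conditionally on the earlier draws. We take $x=x_J$ and $\theta=\theta_J$.

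\emph{The first draw.} Let $\delta=G(u)-\bar G(x_1)$. Since $y_0=0$ and $\ip{x_1}{u-x_1}\le\norm u^2/4\le N/4$, inequality \eqref{eq:opt} gives $\ip{\theta_1}{x_1-u}\ge\delta-\lambda_1N/8$. By \eqref{eq:Xi},
\[
 \Xi_G(2\theta_1)\ge-\delta+2\ip{\theta_1}{x_1-u}\ge\delta-\lambda_1N/4 .
\]
Hence $\E\delta\le W_G(4\lambda_1)+\lambda_1N/4$. Lemma~\ref{lem:rival} with $s=4\lambda_1$ now yields
\[
 \E\norm{x_1-u}\le\sqrt{2\pi\lambda_1}\left(\frac{W_G(4\lambda_1)}{\lambda_1}+\frac N8\right).
\]
As $\norm{x_1-u}\le\sqrt N$, the first term of the claim bounds $\E\norm{x_1-u}^2$.

\emph{Later draws.} For $j\ge2$ we have $\lambda_{j-1}=\lambda_j/2$, so
\[
 \tfrac{\lambda_j}2(x_j-y_{j-1})=\tfrac{\lambda_j}2(x_j-x_{j-1})-\theta_{j-1}.
\]
Substituting this into \eqref{eq:opt} and using \eqref{eq:Xi},
\[
 \frac{\lambda_j}2\ip{x_j-x_{j-1}}{x_j-u}\le\bar G(x_j)-G(u)+\ip{\theta_{j-1}+\theta_j}{x_j-u}\le\Xi_G(\theta_{j-1}+\theta_j).
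\]
Also $\norm{x_j-u}^2-\norm{x_{j-1}-u}^2\le2\ip{x_j-x_{j-1}}{x_j-u}$, and $\theta_{j-1}+\theta_j$ is $(3\lambda_j/2)$-dominated. So draw $j$ increases the expected squared distance by at most $4W_G(3\lambda_j/2)/\lambda_j$. Summing over $j$ completes the proof.
\end{proof}

\section{The Private Selection Algorithm}

We fix the parameters
\[
 L=\lceil\log_2(2N)\rceil,\qquad R=3L+20,\qquad J=4R,\qquad\mu_i=2^{i-L}.
\]
They satisfy
\begin{equation}\label{eq:par}
 \mu_0N\le1,\qquad\mu_R\ge10^4JN,\qquad\sqrt{2\pi N\cdot2^{1-J}\mu_R}\le\frac1{4N\mu_R}.
\end{equation}
The first two follow from $N\le2^{L-1}$, $J\le92\cdot2^{L-1}$ and $\mu_R=2^{2L+20}$. The third is equivalent to $64\pi(N\mu_R)^3\le2^J$, which holds because $N\mu_R\le2^{R-1}$.

\begin{algorithm}[h]
\caption{$\mathsf{Select}(D,\eta)$}\label{alg:select}
\begin{algorithmic}[1]
\State Set $G_0=\eta f_D$ and $z_0=0$.
\For{$i=0,\dots,R-1$}
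 \State Draw a fresh standard Gaussian vector $g_i$, and set $t_i=12J\mu_i$.
 \State Set $G_{i+1}(v)=G_i(v)-\frac{\mu_i}2\norm{v-z_i}^2+\sqrt{t_i}\ip{g_i}{v}$ for $v\in\cF$.
 \State Set $z_{i+1}=\mathsf{Locate}(G_{i+1},\mu_{i+1},J)$.
\EndFor
\State Return the point $\widehat v\in\cF$ nearest to $z_R$.
\end{algorithmic}
\end{algorithm}

On $\{0,1\}^N$ we have $\norm v^2=\sum_jv_j$. So each $G_i$ is $\eta f_D$ plus an affine function determined by the earlier vectors $g$ and $z$. For the same reason, the last line is one oracle call with $c=0$. The nearest point is almost surely unique, because $z_R$ has a density.

\subsection{Privacy Analysis}

\begin{proposition}\label{prop:priv}
$\mathsf{Select}(D,\eta)$ is $2RJ\eta$-DP.
\end{proposition}
\begin{proof}
Condition on the vectors $g_i$, which are independent of $D$. Given the earlier draws, the objectives for neighboring databases differ by at most $\eta$ pointwise. The same then holds for their envelopes and for the functions \eqref{eq:F}. So each of the $RJ$ draws is $2\eta$-DP, and the output is a post-processing of these draws.
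\end{proof}

\subsection{Accuracy Analysis}

\begin{proposition}\label{prop:acc}
With probability at least $1-1/e$, the output of $\mathsf{Select}(D,\eta)$ has error at most $504RJ\ell/\eta$.
\end{proposition}
\begin{proof}
Let $u_i$ be the lexicographically first maximizer of $G_i$. For $i\ge1$, Proposition~\ref{prop:locate} gives $z_i=\widehat x_i+\widehat\theta_i/\mu_i$, where $\widehat\theta_i$ is $\mu_i$-dominated conditionally on $G_i$. For $i=0$, take $\widehat x_0=\widehat\theta_0=0$. Define
\[
 m_i=\mu_i\,\E\norm{\widehat x_i-u_i}^2 .
\]

\emph{Step 1: the effect of one update.} For $b\ge0$, put
\[
 \Delta_{i,b}(v)=-\frac{\mu_i}2\norm{v-z_i}^2+\frac{\mu_i}2\norm{u_i-z_i}^2+b\ip{g_i}{v-u_i},
\]
where the last term is omitted when $b=0$. We expand $z_i$ and use $\norm{v-\widehat x_i}^2\ge\frac12\norm{v-u_i}^2-\norm{u_i-\widehat x_i}^2$ to get
\begin{equation}\label{eq:Delta}
 \Delta_{i,b}(v)\le\mu_i\norm{u_i-\widehat x_i}^2+\ip{\widehat\theta_i+bg_i}{v-u_i}-\frac{\mu_i}4\norm{v-u_i}^2 .
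\end{equation}
Conditionally on $G_i$, the point $u_i$ is fixed and $\widehat\theta_i+bg_i$ is $(\mu_i+b^2)$-dominated. Lemma~\ref{lem:offset} therefore gives
\begin{equation}\label{eq:B}
 \E\max_v\Delta_{i,b}(v)\le m_i+2\ell\,(1+b^2/\mu_i).
\end{equation}

\emph{Step 2: $m_i\le100J\ell$ for all $i$.} By \eqref{eq:par}, $m_0\le1$. Assume the bound for some $i<R$. Conditionally on $G_i$ and $z_i$, apply Lemma~\ref{lem:smooth} with $A=G_i-\frac{\mu_i}2\norm{\cdot-z_i}^2$ and $t=t_i$. We have $\psi(0)\ge A(u_i)$ and $G_i(v)\le G_i(u_i)$ for all $v$. Hence
\[
 \psi(b)-\psi(0)\le\E_{g_i}\max_v\Delta_{i,b}(v).
\]
Take $b=2\sqrt{t_i}$, so that $b^2/\mu_i=48J$, and average using \eqref{eq:B}. This shows that
\[
 \E W_{G_{i+1}}(s)\le rs\quad\text{for }0<s\le3t_i,\qquad\text{where }r=\frac{m_i+2\ell+96J\ell}{24J\mu_i}.
\]
Now apply Proposition~\ref{prop:locate} to $G_{i+1}$ and average. Every argument of $W$ there is at most $2\mu_{i+1}\le3t_i$, and $\lambda_1\le2^{1-J}\mu_R$. By \eqref{eq:par},
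\[
 \E\norm{\widehat x_{i+1}-u_{i+1}}^2\le\frac{4r+N/8}{4N\mu_R}+6(J-1)r\le6Jr+\frac1{\mu_R}.
\]
Multiplying by $\mu_{i+1}=2\mu_i$ gives
\[
 m_{i+1}\le\tfrac12\,(m_i+2\ell+96J\ell)+1\le100J\ell .
\]

\emph{Step 3: $u_R$ has a good score.} Let $\tau_i=G_{i+1}-G_i$. Then $G_{i+1}(u_{i+1})\ge G_i(u_i)+\tau_i(u_i)$, and summing gives $G_R(u_R)\ge G_0(u_0)+\sum_{i<R}\tau_i(u_i)$. On the other hand, $G_R(u_R)=G_0(u_R)+\sum_{i<R}\tau_i(u_R)$. Therefore
\[
 0\le\eta\big(f_D(u_0)-f_D(u_R)\big)\le\sum_{i<R}\big(\tau_i(u_R)-\tau_i(u_i)\big)\le\sum_{i<R}\max_v\Delta_{i,\sqrt{t_i}}(v).
\]
By \eqref{eq:B} and Step 2, the right side has expectation at most $R(100J\ell+2\ell+24J\ell)\le126RJ\ell$. By Markov's inequality, $u_R$ has error at most $504RJ\ell/\eta$ except with probability $1/4$.

\emph{Step 4: the output is $u_R$.} Since $\widehat v$ is nearest to $z_R$, we have $\Delta_{R,0}(\widehat v)\ge0$. If $\widehat v\ne u_R$, then $\norm{\widehat v-u_R}\ge1$, and \eqref{eq:Delta} implies
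\[
 \frac{\mu_R}8\le\mu_R\norm{u_R-\widehat x_R}^2+\max_v\Big\{\ip{\widehat\theta_R}{v-u_R}-\frac{\mu_R}8\norm{v-u_R}^2\Big\}.
\]
The right side is always nonnegative. By Step 2 and Lemma~\ref{lem:offset}, its expectation is at most $100J\ell+4\ell\le104J\ell$. So $\Pr[\widehat v\ne u_R]\le832J\ell/\mu_R<1/10$ by \eqref{eq:par}. The total failure probability is below $1/4+1/10<1/e$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lceil\log(4/\beta)\rceil$ and $\eta=\eps/(8kRJ)$. Run $\mathsf{Select}(D,\eta)$ independently $k$ times, and choose one of the outputs with weights $e^{\eps f_D/8}$. Call the resulting law $P_D$. By Proposition~\ref{prop:priv} and composition, it is $(\eps/2)$-DP. By Proposition~\ref{prop:acc}, except with probability $e^{-k}+\beta/4\le\beta/2$ its error is at most
\[
 \frac{4032\,kR^2J^2\ell+8\log(4k/\beta)}{\eps}
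 =O\!\left(\frac{\log|\cF|\log^4(2N)\log(1/\beta)}{\eps}\right).
\]

Next we implement the draws. Put $q=\beta/4$ and $\tau=\eps q2^{-N}/8$. Replace each of the $kRJ$ exact draws by the sampler of Lemma~\ref{lem:sample} with $\xi=\tau/(kRJ)$. Coupling the draws one at a time shows that the resulting law $\widetilde P_D$ is within total variation distance $\tau$ of $P_D$. Every $\lambda_j$ and its inverse is polynomially bounded in $N$. Every center $a$ is zero or an earlier sample, so it has polynomial norm. The cost is therefore as claimed.

It remains to restore pure privacy. With probability $q$ we discard the score, draw $z$ uniformly from $[0,1]^N$, and return the point of $\cF$ nearest to $z$. That point is almost surely unique, so its law $U$ does not depend on $D$. Also $U(v)\ge2^{-N}$ for every $v\in\cF$, since $v$ is returned whenever $z$ rounds to $v$ coordinatewise. The final law is $Q_D=(1-q)\widetilde P_D+qU$. The law $Q^0_D=(1-q)P_D+qU$ is $(\eps/2)$-DP, and for every $v$,
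\[
 |Q_D(v)-Q_D^0(v)|\le\tau\le\tfrac\eps8\,Q_D^0(v).
\]
So for neighbors $D,D'$,
\[
 \frac{Q_D(v)}{Q_{D'}(v)}\le e^{\eps/2}\,\frac{1+\eps/8}{1-\eps/8}\le e^\eps .
\]
The failure probability is at most $\beta/2+\tau+q\le\beta$.
\end{proof}

\begin{remark}[Computational model]
As in \cite{Zou26}, all running times count real arithmetic, elementary functions, and uniform and Gaussian draws at unit cost. We do not assume exact sampling from \eqref{eq:F} or exact evaluation of it.
\end{remark}

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollaries~\ref{cor:comb} and~\ref{cor:erm}]
For the first, $f_D(v)=\sum_i\ip{a_i}{v}$ has sensitivity one, and an oracle call maximizes the linear function with weight vector $c\sum_ia_i+\theta$. For the second, identify $q$ with its vector of values on the separator set, and put $f_D(q)=-\sum_iq(a_i)$. An oracle call is then a weighted minimization, with weight $c$ on each record and weight $-\theta_j$ on the $j$-th separator point.
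\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
We follow the recursive thresholding of \cite{GKKM22}, with Theorem~\ref{thm:main} in place of the exponential mechanism. Let $T=\lceil\log_2(2n)\rceil$ and $M=2^T$. Restricting values to the grid $\{0,1/M,\dots,1-1/M\}$ increases the optimal total loss by at most $n/M\le1$.

At the start of stage $t=0,\dots,T-1$, the first $t$ binary digits of every value $h(a)$ are fixed, in a way that is monotone in $a$. They divide $X$ into at most $2^t$ nonempty parts. A part $P$ takes values in a block $I$ of the grid, with least element $p$ and diameter below $2^{-t}$. Order constraints between different parts hold automatically, so the best completion is found part by part. For an up-set $S$ of $P$, define
\[
 f_D(S)=-2^{t-1}\min_h\sum_{i:\,a_i\in P}\big(\phi(h(a_i),b_i)-\phi(p,b_i)\big).
\]
The minimum is over monotone $h:P\to I$ that take values in the upper half of $I$ exactly on $S$. Each summand has absolute value at most $2^{-t}$, so $f$ has sensitivity one. By Dilworth's theorem $P$ is a union of at most $w$ chains, so it has at most $(N+1)^w$ up-sets.

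An oracle call optimizes a function of the form $\sum_{a\in P}\varphi_a(h(a))$ over monotone $h:P\to I$. Such a function is affine in the indicators $\mathbf 1[h(a)\ge j/M]$, and the constraints on these indicators are implications. This is a maximum closure problem on at most $NM$ nodes, solved by a minimum cut \cite{Pic76}. The value $f_D(S)$ is computed in the same way.

For each part, we select $S$ by Theorem~\ref{thm:main} with parameters $\eps/(2T)$ and $\beta/M$, using only the records in that part. This fixes the next digit and keeps the digits monotone. Replacing a record affects at most two parts per stage, so the algorithm is $\eps$-DP. There are fewer than $M$ selections. With probability at least $1-\beta$, all of them have error at most
\[
 \mathcal E=O\big(w\log^5(2N)\,T\log(M/\beta)/\eps\big).
\]
Stage $t$ then increases the total loss of the best completion by at most $2^t\cdot2^{1-t}\mathcal E=2\mathcal E$. The excess total loss is at most $1+2T\mathcal E$, and dividing by $n$ gives the claim.
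\end{proof}

\section*{AI Disclosure}
This paper was written by an AI system. Its proofs have not been refereed or machine-checked.

\appendix
\section{Proof of the Sampling Lemma}\label{app}

We use two published results.
\begin{enumerate}[label=(\roman*)]
\item Let $V$ be $m$-strongly convex on $\R^N$ with $\Lambda$-Lipschitz gradient. Random-walk Metropolis for the density proportional to $e^{-V}$, with Gaussian increments of covariance $I/(\Lambda N)$, has $L^2$ spectral gap at least $c_0m/(\Lambda N)$ for a universal $c_0>0$. This is the lower bound in \cite[Theorem~1]{ALPW24}, which does not require twice differentiability.
\item Let a convex function be $B$-Lipschitz on a ball of radius $\rho$ in $\R^N$. The ellipsoid method finds its minimum value on the ball to within $\gamma$ using $O(N^2\log(2+B\rho/\gamma))$ value and subgradient queries and polynomially many operations \cite[Section~2.2]{Bub15}.
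\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Write $F=F_{G,a,\lambda}$ and let $p$ be the target density. The additive constant in $G$ does not affect $p$, so we take it to be zero.

\emph{Mixing.} By Lemma~\ref{lem:F}, result (i) applies to $V=-F$ with $m=\lambda/3$ and $\Lambda=\lambda$. So the spectral gap is at least $c_0/(3N)$. The maximizer $y^*$ of $F$ satisfies $y^*=x(y^*)\in K$, hence $\norm{y^*}^2\le N$. The two curvature bounds give
\[
 p(y)\ge\Big(\frac{\lambda}{6\pi}\Big)^{N/2}e^{-\lambda\norm{y-y^*}^2/2}\ge\Big(\frac{\lambda}{6\pi}\Big)^{N/2}e^{-\lambda\norm y^2-\lambda N}.
\]
Start the chain from the centered Gaussian with covariance $I/(2\lambda)$. Its density is at most $6^{N/2}e^{\lambda N}p$. So after $S=O\big(N(N+\lambda N+\log(1/\xi))\big)$ steps the chain is within total variation distance $\xi/2$ of $p$.

\emph{Truncation.} The run uses $(S+1)N$ standard normal variables. Replace by zero each one whose absolute value exceeds $\sqrt{2\log(8(S+1)N/\xi)}$. This changes the run with probability at most $\xi/4$. All visited and proposed points then have norm polynomial in $N$, $\lambda$, $1/\lambda$ and $\log(1/\xi)$.

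\emph{Evaluation.} Let $h(\theta)=\max_{v\in\cF}\{G(v)+\ip\theta v\}$. One oracle call gives its value and a subgradient. We have $-\frac{3\lambda}4\norm b^2=\min_\theta\{\ip\theta b+\norm\theta^2/(3\lambda)\}$. So by the minimax theorem, the maximum in \eqref{eq:square} equals
\[
 \min_{\theta\in\R^N}\Big\{h(\theta)-\ip\theta z+\frac{\norm\theta^2}{3\lambda}\Big\}.
\]
All subgradients of $h$ lie in $K$. Hence the minimizer has norm at most $\frac{3\lambda}2(\norm z+\sqrt N)$, and on the ball of this radius the function is $2(\norm z+\sqrt N)$-Lipschitz. By (ii), we can evaluate $F$ to within $\xi/(8S)$ at the stated cost. The map $b\mapsto\min\{1,e^b\}$ is $1$-Lipschitz, so each acceptance probability changes by at most $\xi/(4S)$. Over $S$ steps this adds at most $\xi/4$, and the three errors sum to at most $\xi$.
\end{proof}
\end{document}
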